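\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\uh}{\underline{h}}
\newcommand{\norm}[1]{\lVert#1\rVert}

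\title{The sharp bunching threshold for continuity\\ of Lyapunov exponents in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a subshift of finite type with its metric of parameter $\theta$, let $A:\Sigma\to\GL_d(\R)$ be a Lipschitz cocycle, and let $\Lambda$ be the growth rate of its distortion. For $d=2$, the Lyapunov exponents with respect to a Gibbs measure depend continuously on $A$ under the fiber-bunching condition $\theta\Lambda<1$. This was conjectured by Viana and proved by Backes, Brown and Butler. We show that the statement is false for every $d\geq3$, and that the right condition is $\theta\Lambda^2<1$. Below this threshold the top exponent is continuous in every dimension, with no irreducibility assumption. Immediately above it, there are points of discontinuity. The proof of continuity uses a stochastic dominance criterion of Bénard and de Saxcé.
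\end{abstract}

\tableofcontents

\section{Introduction}

A linear cocycle over a hyperbolic base consists of a transitive two-sided subshift of finite type $(\Sigma,\sigma)$, an ergodic probability measure $\mu$ on $\Sigma$, and a map $A:\Sigma\to\GL_d(\R)$. The products $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$ have Lyapunov exponents $\lambda_1(A,\mu)\geq\dots\geq\lambda_d(A,\mu)$. We fix $\theta\in(0,1)$ and consider maps that are Lipschitz for the metric
\[
d_\theta(x,y)=\theta^{\min\{|i|\,:\,x_i\neq y_i\}}.
\]
Hölder maps are covered by changing $\theta$. The cocycle is \emph{fiber-bunched} if $\theta\Lambda(A)<1$, where
\[
\Lambda(A)=\lim_{n\to\infty}\ \max_{x\in\Sigma}\big(\norm{A^n(x)}\,\norm{A^n(x)^{-1}}\big)^{1/n}.
\]

The dependence of the exponents on $A$ was first understood for products of independent matrices. Furstenberg--Kifer \cite{FK} and Hennion \cite{He} proved continuity under irreducibility conditions. These were removed by Bocker--Viana \cite{BV} for $d=2$, and by Avila--Eskin--Viana \cite{AEV} in all dimensions. For cocycles that depend on the whole sequence $x$, continuity can fail in the uniform topology \cite{Bo}, and even in the Hölder topology \cite{BV}. Viana conjectured that fiber-bunching restores it \cite[Chapter 10]{Vi}. Backes, Brown and Butler \cite{BBB} proved this for $d=2$, and Butler \cite{Bu} found discontinuities arbitrarily close to the fiber-bunched range. For $d\geq3$, continuity is known at fiber-bunched cocycles that satisfy pinching and twisting conditions, see \cite{DKP}. To our knowledge the general question has remained open. Our purpose is to answer it.

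\subsection{Main results}

The \emph{past} and the \emph{future} of $x\in\Sigma$ are $x^-=(x_i)_{i\leq0}$ and $x^+=(x_i)_{i\geq0}$.

\begin{definition}
An ergodic, fully supported, $\sigma$-invariant probability measure $\mu$ is \emph{$K$-quasi-product} if, for each symbol $a$, the measure $\mu(\,\cdot\mid x_0=a)$ has a density with values in $[K^{-1},K]$ with respect to the product of its past and future marginals.
\end{definition}

Gibbs measures of Hölder potentials \cite{Bow} have this property, with $K$ locally bounded in terms of the potential. We begin with the positive statement.

\begin{thmx}[Continuity of the top exponent]\label{thA}
Let $A_k:\Sigma\to\GL_d(\R)$ have bounded Lipschitz constants and converge uniformly to $A:\Sigma\to\GL_d(\R)$. Let $\mu_k,\mu$ be $K$-quasi-product measures with $\mu_k\to\mu$ in the weak-$*$ topology. If
\[
\theta\,\Lambda(A)^2<1,
\]
then $\lambda_1(A_k,\mu_k)\to\lambda_1(A,\mu)$. If every $A_k(x)$ depends only on $x^+$, then $\theta\Lambda(A)<1$ suffices.
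\end{thmx}

Exterior powers give access to the other exponents.

\begin{thmx}[Continuity of the spectrum]\label{thB}
Let $A_k\to A$ and $\mu_k\to\mu$ be as above. Then $\lambda_j(A_k,\mu_k)\to\lambda_j(A,\mu)$ for all $j$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\theta\,\Lambda(A)^{2\lfloor d/2\rfloor}<1$;
\item all the $A_k$ depend on the same finite set of coordinates.
\end{enumerate}
\end{thmx}

For $d=3$, condition (i) is that of Theorem \ref{thA}. Case (ii) contains Markov products of finitely many matrices in any dimension, treated for $d=2$ by Malheiro--Viana \cite{MV}.

The square in Theorem \ref{thA} cannot be removed, or even lowered.

\begin{thmx}[Discontinuity above the threshold]\label{thC}
Let $d\geq3$ and $L>\theta^{-1/2}$. There exist a fully supported Bernoulli measure $\mu$ on $\{0,1\}^{\Z}$, a diagonal cocycle $A$ depending only on $x_0$ with $\norm{A(x)}\norm{A(x)^{-1}}\leq L$, and locally constant cocycles $A_\ell$ converging to $A$ in the Lipschitz norm, such that
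\[
\limsup_{\ell\to\infty}\lambda_1(A_\ell,\mu)<\lambda_1(A,\mu).
\]
\end{thmx}

For $L<\theta^{-1}$ these cocycles are fiber-bunched. The theorem of Backes, Brown and Butler therefore extends to no dimension $d\geq3$.

\subsection{Mechanism of the proofs}

After a change of coordinates, the cocycle acts on vectors as a Markov chain whose state includes the past. As in \cite{FK}, the only obstacle to continuity is an invariant family $E$ of slowly growing subspaces, called the \emph{equator} in \cite{AEV}. We must show that the perturbed chains spend little time near $E$, although they do not preserve it.

Bénard and de Saxcé \cite{BS} proved that random walks on finite-volume homogeneous spaces do not accumulate on invariant subspaces, assuming only a first moment. We use the first of the following two steps of their method, and our inductive step resembles the second.
\begin{enumerate}
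\item If a function decreases with high probability and has controlled variations, then its increments are stochastically dominated by a fixed variable of negative mean \cite[Lemma 2.2]{BS}. These hypotheses survive a bounded change of density, which is all the information we have on the transition laws.
\item A drift available only on a compact set can be glued to a drift out of the cusp \cite[Lemma 3.2 b)]{BS}. The argument is additive and needs no exponential moment.
\end{enumerate}
For us the local drift separates a vector $v$ from an $r$-plane $F$ while both are near $E$. The cusp is the region where the $(r+1)$-plane $F+\R v$ is also near $E$, and we control its excursions only in mean. This leads to a descending induction on $r$. Additive drift functions built from such angles, and an induction on the dimension of the planes, already occur in \cite{AEV}.

Gluing shows that two separated $r$-planes cannot both stay long near $E$. To bound the stay of a single plane, we launch a copy of it at every time and drive all copies by the same sequence. The mean number of survivors is comparable to the mean exit time, and the two-plane estimate bounds its second moment. This argument takes the place of the couplings of \cite{AEV}. The copies have different pasts, so the planes they span depend on the future. The condition $\theta\Lambda^2<1$ makes that dependence fade.

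Theorem \ref{thC} uses the Mañé--Bochi device of sending an expanded direction onto a contracted one \cite{Bo,BV,Bu}. To do this at time $0$, the perturbation must know what happened at time $-i$, which costs a factor $\theta^{-i}$ in Lipschitz norm. A third coordinate lets us insert the correction at time $-i/2$ and carry it to time $0$. The cost drops to about $\theta^{-i/2}$.

\bigskip
\noindent\textbf{Structure of the paper}

Section \ref{S2} sets up the Markov chains and constructs the equator.

Section \ref{S3} establishes stochastic dominance for two drift functions.

Section \ref{S4} carries out the induction and proves Theorems \ref{thA} and \ref{thB}.

Section \ref{S5}, which can be read independently, proves Theorem \ref{thC}.

Section \ref{S6} lists the cases we leave open.

\section{Cocycles as Markov chains}\label{S2}

Until the end of Section \ref{S4} we work under the assumptions of Theorem \ref{thA}. Objects without the index $k$ refer to the limit $(A,\mu)$.

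If a past $p$ and a future $f$ satisfy $p_0=f_0$, they form a sequence $pf\in\Sigma$. Let $W_a$ be the set of futures with $f_0=a$, and $m^k_a$ the law of $x^+$ under $\mu_k(\,\cdot\mid x_0=a)$. Let $\PP_p$ be the law of $x^+$ under $\mu_k$ given $x^-=p$, with expectation $\E_p$. When using $\PP_p$ we restrict to a set of pasts of full measure, stable under appending symbols, on which
\begin{equation}\label{eq:K}
K^{-1}m^k_{p_0}\leq\PP_p\leq K m^k_{p_0}
\end{equation}
and on which the Markov property holds: under $\PP_p$, the law of $\sigma^nf$ given $f_1,\dots,f_n$ is $\PP_{pf_1\cdots f_n}$. Averaging over $p$ gives
\begin{equation}\label{eq:K2}
m^k_a(\sigma^nf\in\,\cdot\mid f_1,\dots,f_n)\leq K m^k_{f_n},
\end{equation}
and the same holds for $m_a$.

\subsection{Reduction to the past}

We use holonomies in the manner of Bonatti, Gómez-Mont and Viana \cite{BGV}. Set $\vartheta=\theta^{1/2}$, or $\vartheta=\theta$ if all $A_k$ depend only on the future. Fix $\Lambda>\Lambda(A)$ such that
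\[
\zeta:=\vartheta\Lambda<1.
\]

\begin{lemma}\label{reduction}
To prove Theorem \ref{thA}, we may replace $A_k,A$ by continuous cocycles $B_k\to B$ equipped with continuous families of matrices $H^k_{x,x'}\to H_{x,x'}$, defined when $x^+=x'^+$. Both convergences are uniform, and the following hold for some $C_0\geq1$, for all large $k$ and for the limit.
\begin{enumerate}[label=(\roman*)]
\item $B_k^n(x)$ depends only on $(x_i)_{i\leq n}$.
\item $H^k_{x,x}=I$, $\;H^k_{x',x''}H^k_{x,x'}=H^k_{x,x''}$, and $B_k(x')H^k_{x,x'}=H^k_{\sigma x,\sigma x'}B_k(x)$.
\item $\norm{B^n_k}\leq C_0$, $\;\norm{(B_k^n)^{-1}}\leq C_0\Lambda^n$, and $\norm{H^k}\leq C_0$.
\item If $p_0=p'_0$ and $f,g\in W_{p_0}$ agree up to index $n$, then
\[
\norm{B_k^n(p'f)\,(H^k_{pf,p'f}-H^k_{pg,p'g})}\leq C_0\vartheta^n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $N$ with $\norm{A_k^N(x)}\norm{A_k^N(x)^{-1}}\leq\Lambda^N$ for all $x$ and all large $k$. Put $a_k(x)=\norm{A_k^N(x)}^{1/N}$. Cut a product into blocks of length $N$ in the $N$ possible ways, and take the geometric mean of the resulting bounds. This gives
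\[
\norm{A_k^n(x)}\leq C\prod_{i<n}a_k(\sigma^ix),\qquad
\norm{A_k^n(x)^{-1}}\leq C\Lambda^n\prod_{i<n}a_k(\sigma^ix)^{-1}.
\]
Dividing $A_k$ by $a_k$ preserves our assumptions and shifts $\lambda_1$ by $\int\log a_k\,d\mu_k$, which converges to $\int\log a\,d\mu$. So we may assume $\norm{A_k^n}\leq C$ and $\norm{(A_k^n)^{-1}}\leq C\Lambda^n$.

We drop the index $k$. For $x^+=x'^+$ and $x^-=y^-$ define
\[
H^s_{x,x'}=\lim_n A^n(x')^{-1}A^n(x),\qquad H^u_{x,y}=\lim_n A^n(\sigma^{-n}y)A^n(\sigma^{-n}x)^{-1}.
\]
Consecutive terms differ by at most $C(\theta\Lambda)^n$ times the distance between the two points. Hence the limits exist, are continuous, and converge uniformly as $k\to\infty$. They satisfy $\norm{H^s_{x,x'}-I}\leq Cd_\theta(x,x')$ and $\norm{H^u_{x,y}-I}\leq Cd_\theta(x,y)$.

Pick a future $f^a\in W_a$ for each symbol $a$, and set
\[
U(x)=H^u_{x,\,x^-f^{x_0}},\qquad B(x)=U(\sigma x)A(x)U(x)^{-1},\qquad H_{x,x'}=U(x')H^s_{x,x'}U(x)^{-1}.
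\]
If $x,y$ agree at all indices $\leq1$, then $H^u_{\sigma x,\sigma y}A(x)=A(y)H^u_{x,y}$, whence $B(x)=B(y)$. This is (i). Items (ii) and (iii) are immediate.

For (iv), write $x=pf$, $x'=p'f$, $y=pg$, $y'=p'g$. Then
\begin{equation}\label{eq:loop}
H_{x,x'}-H_{y,y'}=U(x')\big(H^s_{x,x'}-H^u_{y',x'}H^s_{y,y'}H^u_{x,y}\big)U(x)^{-1}.
\end{equation}
If $A$ depends only on the future, then $H^s=I$ and this is $O(\theta^n)$. In general let $j=\lfloor n/2\rfloor$. By (i) and (ii),
\[
B^j(x')(H_{x,x'}-H_{y,y'})=(H_{\sigma^jx,\sigma^jx'}-H_{\sigma^jy,\sigma^jy'})B^j(x).
\]
The four shifted points agree on $[-j,j]$, so by \eqref{eq:loop} the right side is $O(\theta^{n/2})$. It remains to multiply on the left by the bounded matrix $B^{n-j}(\sigma^jx')$.
\end{proof}

\subsection{Frames}

Transporting a vector from one past to another makes it a function of the future. We need a class of such functions that is stable under transport and under linear span.

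\begin{definition}
Fix $k$ and a past $p$. For a map $M$ from $W_{p_0}$ to $d\times r$ matrices, let
\[
[M]=\sup\big\{\vartheta^{-n}\norm{B_k^n(pf)(M(f)-M(g))}\ :\ n\geq0,\ f_i=g_i\text{ for }i\leq n\big\}.
\]
Let $s(M)$ be the infimum over $f$ of the least singular value of $M(f)$. We call $M$ an \emph{$r$-frame over $p$} if $[M]<\infty$ and $s(M)>0$. Its \emph{roughness} is $\omega(M)=[M]/s(M)$.
\end{definition}

Deleting columns does not increase the roughness.

\begin{lemma}\label{frames}
Let $M$ be a frame over $p$.
\begin{enumerate}[label=(\alph*)]
\item For all $f,g$ we have $M(g)=(I+D)M(f)$ for some $D$ with $\norm D\leq\omega(M)$.
\item Given $f_1,\dots,f_n$, the map $\sigma^nf\mapsto B_k^n(pf)M(f)$ is a frame over $pf_1\cdots f_n$, of roughness at most $C_0\zeta^n\omega(M)$.
\item If $\omega(M)\leq1/2$, there is $Q\in\GL_r(\R)$ such that $[MQ]\leq1/2$ and all singular values of all $M(f)Q$ lie in $[1/2,3/2]$. We call $MQ$ a \emph{normalization} of $M$.
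\item If $p'_0=p_0$, the map $M'(f)=H^k_{pf,p'f}M(f)$, viewed over $p'$, satisfies $[M']\leq C_0([M]+\sup\norm M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $n=0$ in the definition gives $\norm{M(f)-M(g)}\leq[M]$, hence (a). In (b), the seminorm is at most $\vartheta^n[M]$ and the least singular value is at least $s(M)/(C_0\Lambda^n)$. For (c), choose $Q$ making one value $M(g)Q$ isometric. Then $\norm Q\leq1/s(M)$, so $[MQ]\leq\omega(M)$. For (d), write $B_k^n(p'f)(M'(f)-M'(g))$ as
\[
H^k_{\sigma^n(pf),\sigma^n(p'f)}B_k^n(pf)(M(f)-M(g))+B_k^n(p'f)(H^k_{pf,p'f}-H^k_{pg,p'g})M(g)
\]
and apply Lemma \ref{reduction}.
\end{proof}

\subsection{The equator}

The next statement is a version of the Furstenberg--Kifer theorem \cite{FK} for the limit cocycle. Put $\lambda=\lambda_1(B,\mu)$. We write $E$ for $E(p)$ when the past is clear from the context.

\begin{proposition}\label{equator}
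There is a continuous family of subspaces $E(p)\subsetneq\R^d$, of constant dimension and invariant under $B$ and $H$, and there is $c>0$, such that for every $\eta>0$, as $n\to\infty$,
\begin{align}
\sup_p\ m_{p_0}\big\{f:\norm{B^n(pf)|_E}>e^{n(\lambda-4c)}\big\}&\longrightarrow0,\label{eq:slow}\\
\sup_{p,v}\ m_{p_0}\big\{f:\dist(B^n(pf)v,E)<e^{n(\lambda-\eta)}\dist(v,E)\big\}&\longrightarrow0.\label{eq:fast}
\end{align}
\end{proposition}

\begin{proof}
\underline{Step 1: a measurable family.}
The subspace
\[
S(x)=\{v:\limsup\nolimits_n n^{-1}\log|B^n(x)v|<\lambda\}
\]
is invariant under $B$ and $H$ everywhere, and proper almost everywhere. To a pair $(p,v)$ we attach the section
\[
u_{p,v}(x)=H_{px^+,x}\,v\quad\text{if $x_0=p_0$ and $v\in S(px^+)$},\qquad u_{p,v}(x)=0\quad\text{otherwise}.
\]
A countable collection of such sections spans an $H$-invariant family $V(x)\subset S(x)$, whose dimension depends only on $x^+$. Choose a collection $(p^i,v^i)_i$ that maximizes $\int\dim V\,d\mu$. By maximality, for every $(p,v)$,
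\begin{equation}\label{eq:max}
u_{p,v}(x)\in V(x)\quad\text{whenever $x^+$ lies outside a null set.}
\end{equation}
If $x_0=p_0$, then $B(x)u_{p,v}(x)=u_{p',v'}(\sigma x)$, where $p'=px_1$ and $v'=B(px^+)v$ depend only on $(p,v,x_1)$. Thus $B(x)V(x)\subset V(\sigma x)$ almost everywhere. By ergodicity $\dim V$ is almost surely constant, and the inclusion is an equality.

\smallskip\noindent\underline{Step 2: $V$ depends only on the past.}
For almost every $x$ choose a finite set $I(x)$ of indices, depending measurably on $x^+$, such that the vectors $H_{p^ix^+,x}v^i$, $i\in I(x)$, form a basis of $V(x)$. For a fixed set $I$ and a fixed past, these vectors are the columns of a map $M$ of the future. By Lemma \ref{frames}(d), $[M]\leq C_I$.

Let $x$ have law $\mu$, and let $y$ be a conditionally independent copy of $x$ given $(x_i)_{i\leq n}$. By martingale convergence, $I(x)=I(y)$ with probability tending to $1$. On that event, $V(\sigma^nx)$ and $V(\sigma^ny)$ are the images of $B^n(x)M(x^+)$ and $B^n(x)M(y^+)$. These matrices differ by at most $C_I\vartheta^n$. The least singular value of the first is at least $c(x)\Lambda^{-n}$, with $c(x)>0$. Since $\zeta<1$, the distance between the two subspaces tends to $0$ in probability. But the law of $(\sigma^nx,\sigma^ny)$ does not depend on $n$. The distance is therefore zero, and $V(x)$ is almost surely a function of $x^-$.

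\smallskip\noindent\underline{Step 3: continuity.}
By the quasi-product property and Fubini's theorem, there are futures $g^a\in W_a$ such that $E(p):=V(pg^{p_0})$ satisfies $E(x^-)=V(x)$ almost surely. Since $V$ is $H$-invariant, $E$ is continuous. Its invariance under $B$ and $H$ holds almost everywhere, hence everywhere by full support.

Transport from a typical past shows that, for \emph{every} $p$, we have $V(pf)=E(p)$ for almost every $f$. With \eqref{eq:max} this gives
\begin{equation}\label{eq:zero}
m_{p_0}\{f:v\in S(pf)\}=0\qquad\text{for every $p$ and every $v\notin E(p)$.}
\end{equation}

\smallskip\noindent\underline{Step 4: growth.}
Changing $p$ changes $\norm{B^n(pf)}$ and $\norm{B^n(pf)|_E}$ by a factor of at most $C_0^2$. As $E\subset S$, the top exponent on $E$ is less than $\lambda$, and \eqref{eq:slow} follows for small $c$.

Let $\bar B$ be the cocycle induced on $\R^d/E$. By the Oseledets theorem, for almost every $x$ its vectors of exponent less than $\lambda$ form $S(x)/E$. Suppose \eqref{eq:fast} fails along a sequence of integers $n$, with pasts $p_{(n)}$ and unit vectors $v_{(n)}\in\R^d/E$. Let $f$ have law $m_a$, where $a$ is the last symbol of $p_{(n)}$. The variables $n^{-1}\log\norm{B^n(p_{(n)}f)}$ are bounded and tend to $\lambda$ in probability. Therefore
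\[
\limsup_n\frac1n\int\log|\bar B^n(p_{(n)}f)v_{(n)}|\,dm_a(f)<\lambda.
\]
Average over $0\leq i<n$ the laws of $\big(\sigma^i(p_{(n)}f),\,\R\bar B^i(p_{(n)}f)v_{(n)}\big)$, and let $\nu$ be a limit point. It is invariant under the projectivization of $\bar B$. Its projection to $\Sigma$ is invariant, with future marginal bounded by a multiple of that of $\mu$, so this projection is $\mu$. Also $\int\log(|\bar B(x)v|/|v|)\,d\nu<\lambda$. By Birkhoff's theorem, $\nu\{v\in S(x)/E\}>0$.

On the other hand, \eqref{eq:K2} passes to the limit: under $\nu$, the law of $x^+$ given $(x^-,\R v)$ is at most $Km_{x_0}$. This contradicts \eqref{eq:zero}.
\end{proof}

\section{Controlled drift near the equator}\label{S3}

We turn to the perturbed chains. The equator $E$ always refers to the limit cocycle. From now on, constants $C$ and thresholds for ``$\delta$ small'' do not depend on $\delta$, on $k$, or on the frames. The threshold for ``$k$ large'' may depend on $\delta$, but not on the frames or their pasts.

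\subsection{The dominating variable}

The \emph{height} of a subspace $F$ over a past $p$ is
\[
h(F)=\max_{v\in F\setminus0}\ \dist(v,E(p))/|v|\in[0,1].
\]
The height of a vector or of a matrix is that of its image. The \emph{guaranteed height} of a frame is
\[
\uh(M)=\max_{|\xi|=1}\ \inf_f\ h(M(f)\xi).
\]
It is unchanged by normalization. By Lemma \ref{frames}(a), for every $f$,
\begin{equation}\label{eq:hh}
\uh(M)\leq h(M(f))\leq\uh(M)+2\omega(M).
\end{equation}

Fix $\alpha\in(0,1/2)$ with $4\alpha\log\Lambda\leq c$. For a past $p$ and a vector $w$, consider the event
\[
\cG(p,w)=\big\{\dist(B^n(pf)w,E)\geq e^{n(\lambda-c)}\dist(w,E)\ \text{ and }\ \norm{B^n(pf)|_E}\leq e^{n(\lambda-4c)}\big\}.
\]
It depends only on $f_1,\dots,f_n$. By Proposition \ref{equator}, by \eqref{eq:K}, and because $\mu_k\to\mu$, we can fix $n$ so large that
\[
\PP_p(\cG(p,w))\geq1-\alpha\qquad\text{for all $p,w$ and all large $k$.}
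\]
Set $\Gamma=2C_0^2\Lambda^n$ and define a random variable
\[
Z=\begin{cases}2\log\Gamma&\text{with probability }\alpha,\\-2cn&\text{with probability }1-\alpha.\end{cases}
\]
We also take $n$ large enough that $e^{cn}\geq4$ and $\E Z\leq-1$.

A variable $X$ is \emph{dominated} by $Z$ if $\PP(X>u)\leq\PP(Z>u)$ for all $u$. Let $(\mathsf S_t)$ be the random walk with independent steps distributed as $Z$. As long as the increments of an adapted process are conditionally dominated by $Z$, they can be coupled to lie below those of $(\mathsf S_t)$. Fix $\gamma>0$ with $\E e^{\gamma Z}\leq1$. Then
\begin{equation}\label{eq:ruin}
\PP(\sup\nolimits_t\mathsf S_t\geq u)\leq e^{-\gamma u}.
\end{equation}

We observe the chains every $n$ steps. Let $\cF_t$ be generated by $f_1,\dots,f_{tn}$, and let $M_t$ be the frame obtained from $M$ after $tn$ steps, as in Lemma \ref{frames}(b). The quantities $\uh(M_t)$ and $\omega(M_t)$ are $\cF_t$-measurable.

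Let $g$ be one of the matrices $B_k^n(x)$ or $H^k_{x,x'}$. It converges, uniformly in the base points, to a matrix that respects $E$, and $\norm g\norm{g^{-1}}\leq\Gamma/2$. So for each $\delta>0$, all large $k$ and all subspaces $F$,
\begin{equation}\label{eq:var}
h(F)\geq\delta\ \Longrightarrow\ h(gF)\geq h(F)/\Gamma,\qquad\text{and}\qquad h(gF)\leq\Gamma\max(h(F),\delta).
\end{equation}

\subsection{Two drift functions}

The first function measures the depth of a frame in a neighborhood of the equator.

\begin{lemma}\label{depth}
There is $b_0>0$ such that the following holds for $\delta$ small and $k$ large. If $\omega(M)\leq\delta^2$ and $\delta\leq\uh(M)\leq b_0$, then $\log\big(\uh(M)/\uh(M_1)\big)$ is dominated by $Z$ under $\PP_p$.
\end{lemma}

\begin{proof}
By \eqref{eq:var} the variable is at most $\log\Gamma$. Let $\xi$ realize $\uh(M)$ and put $v(f)=M(f)\xi$. Rescale so that some value $w$ of $v$ is a unit vector. Then $|v(f)-w|\leq\delta^2$ for all $f$, and $\uh(M)\leq\dist(w,E)\leq b_0+2\delta^2$. For large $k$ we have $|B_k^nv(f)-B^nw|\leq2C_0\delta^2$. If $b_0$ and $\delta$ are small, it follows that for every $f\in\cG(p,w)$,
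\[
\dist(B^n_kv(f),E)\geq\tfrac12e^{n(\lambda-c)}\uh(M),\qquad|B_k^nv(f)|\leq2e^{n(\lambda-4c)}.
\]
The event $\cG(p,w)$ is $\cF_1$-measurable. Hence $\uh(M_1)\geq e^{2cn}\uh(M)$ on it.
\end{proof}

The lemma says nothing at heights below $\delta$, where the perturbation may trap the chain. There we use a variant of the vertical angle of \cite{AEV}. Let $M=(N,v)$ be an $(r+1)$-frame with last column $v$, and let $a\in(0,1)$. Define a nonnegative function of the future by
\[
\Psi(M)=-\log\frac{\dist(v,\im N)}{|v|}-\log\max(h(M),a),
\]
where $M,N,v$ are evaluated at that future. We write $\Psi_t$ for the value of $\Psi(M_t)$ at $\sigma^{tn}f$.

\begin{lemma}\label{angle}
For every $a\in(0,1)$ there is $b_1\in(0,1)$ such that, for $k$ large:
\begin{enumerate}[label=(\roman*)]
\item $\Psi_1-\Psi_0\leq2\log\Gamma$ for every frame $M=(N,v)$;
\item if $\uh(M)\geq a$ and $\omega(M),\uh(N),\uh(v)\leq b_1$, then $\Psi_1-\Psi_0$ is dominated by $Z$ under $\PP_p$.
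\end{enumerate}
\end{lemma}

\begin{proof}
The first term of $\Psi$ increases by at most $\log(\Gamma/2)$. By \eqref{eq:var}, the second increases by at most $\log\Gamma$. This is (i).

For (ii), fix $f$ and write $F=\im N(f)$, $P=\im M(f)$, $g=B_k^n(pf)$. By \eqref{eq:hh}, $h(F)$ and $h(v(f))$ are at most $3b_1$. Let $w$ be a unit vector of $P$ orthogonal to $F$. Then $\dist(w,E)\geq h(P)-3b_1$. By Lemma \ref{frames}(a), we may choose the sign of $w$ so that it lies within $O(b_1)$ of a vector $w_0$ independent of $f$. Implied constants do not depend on $b_1$, and we take $k$ so large that $\norm{B_k^n-B^n}\leq b_1$.

Put $\varrho=\dist(gw,gF)$, so that $\dist(gv,gF)=\varrho\dist(v,F)$. Decompose $gw$ along $gF$ and its orthogonal complement in $gP$. This gives
\[
\dist(gw,E)\leq\varrho\,h(gP)+C_0h(gF)\leq\varrho\,h(gP)+O(b_1).
\]
If $f\in\cG(p,w_0)$, we deduce
\[
\varrho\,h(gP)\geq e^{n(\lambda-c)}h(P)-O(b_1),\qquad|gv|/|v|\leq e^{n(\lambda-4c)}+O(b_1).
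\]
Since $h(P)\geq a$, a small enough $b_1$ gives $\Psi_1-\Psi_0\leq\log4-3cn\leq-2cn$ on $\cG(p,w_0)$. Together with (i), this proves (ii).
\end{proof}

\section{Non-accumulation on the equator}\label{S4}

Call a frame \emph{$\delta$-tame} if $\uh(M)\geq\delta$ and $\omega(M)\leq1/\delta$. Lemma \ref{frames}(b) and \eqref{eq:var} give the following \emph{smoothing property}. For each $j\geq1$ there are $C,C'$ such that, for $\delta$ small, $k$ large, $M$ a $\delta$-tame frame and $t_0=\lceil C\log(1/\delta)\rceil$,
\[
\omega(M_t)\leq\delta^j\ \text{ for all }t\geq t_0,\qquad\text{and $M_{t_0}$ is $\delta^{C'}$-tame.}
\]
The main result of this section is the next proposition. Only the case $r=1$ is needed for Theorem \ref{thA}.

\begin{proposition}[Non-accumulation]\label{nonacc}
Let $1\leq r\leq\dim E+1$ and $\eta>0$. There are $a\in(0,1)$ and $C$ such that for $\delta$ small, $k$ large, every $\delta$-tame $r$-frame $M$ and every bounded stopping time $T$,
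\[
\E_p\sum_{t<T}\1\{\uh(M_t)<a\}\leq\eta\,\E_pT+C\log(1/\delta).
\]
\end{proposition}

If $r=\dim E+1$, every $r$-plane has height $1$. By \eqref{eq:hh} and smoothing, the proposition then holds with $a=1/2$. We now fix $r\leq\dim E$ and assume the proposition for $r+1$.

\subsection{Gluing the two drifts}

The induction hypothesis covers the region where Lemma \ref{angle}(ii) does not apply.

\begin{lemma}\label{pair}
There are $b_1\in(0,1)$ and $C$ such that the following holds for $\delta$ small and $k$ large. Let $M=(N,v)$ be a $\delta$-tame $(r+1)$-frame with $\dist(v,\im N)\geq\delta|v|$ at every future. Let $T$ be the first time $t\geq0$ at which $\uh(N_t)\geq b_1$ or $\uh(v_t)\geq b_1$. Then $\E_pT\leq C\log(1/\delta)$.
\end{lemma}

\begin{proof}
Put $R=1+2\log\Gamma$. Take $a$ from the induction hypothesis with $\eta=1/(2R)$, and then $b_1$ from Lemma \ref{angle}. Let $t_0\leq C\log(1/\delta)$ be such that $\omega(M_t)\leq b_1$ for $t\geq t_0$. By Lemma \ref{angle} and the Markov property, on $\{t<T\}$,
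\[
\E_p[\Psi_{t+1}-\Psi_t\mid\cF_t]\leq-1+R\,\1\{\uh(M_t)<a\}+R\,\1\{t<t_0\}.
\]
Let $T'$ be the minimum of $T$ and a constant. Multiply by $\1\{t<T'\}$, which is $\cF_t$-measurable, take expectations and sum over $t$. Since $\Psi\geq0$,
\[
-\E_p\Psi_0\leq-\E_pT'+\tfrac12\E_pT'+C\log(1/\delta).
\]
Finally $\Psi_0\leq\log(1/\delta)+\log(1/a)$. We conclude by monotone convergence.
\end{proof}

\subsection{Exit times}

Set $b=\min(b_0,\,b_1/(4\Gamma))$. For an $r$-frame $M$, let
\[
\tau=\inf\{t\geq0:\uh(M_t)\geq b\}.
\]

\begin{lemma}\label{exit}
There is $C_1$ such that for $\delta$ small and $k$ large, every $\delta$-tame $r$-frame satisfies $\E_p\tau\leq C_1\log(1/\delta)$.
\end{lemma}

\begin{proof}
By smoothing, and after replacing $\delta$ by a fixed power, we may assume that $\uh(M)\geq\delta$ and $\omega(M_t)\leq b$ for all $t\geq0$. Let $t_1\leq C\log(1/\delta)$ be such that $\omega(M_t)\leq\delta^8$ for $t\geq t_1$. A time $l<\tau$ is \emph{shallow} if $l<t_1$ or $\uh(M_l)\geq\delta^2$, and \emph{deep} otherwise. Write $\mathsf m=m^k_{p_0}$, and regard $\tau$ as a function on $W_{p_0}$.

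\smallskip\noindent\underline{Step 1: shallow times are few.}
Put $u=2\log(1/\delta)$. By \eqref{eq:ruin} and the law of large numbers, with probability at least $1/2$ the walk $(\mathsf S_t)$ stays below $u$ and falls below $-u$ within $\lceil2u\rceil$ steps. Apply Lemma \ref{depth} with $\delta^4$ in place of $\delta$. It shows that, at a shallow time $l\geq t_1$, we have $\tau\leq l+\lceil2u\rceil$ with conditional probability at least $1/2$. The expected number of shallow times is thus at most $C\log(1/\delta)$ under $\PP_p$. By \eqref{eq:K}, the same holds under $\mathsf m$.

\smallskip\noindent\underline{Step 2: a deep copy and a fresh copy do not coexist for long.}
Consider an atom of $\cF_l$ on which $l$ is deep and $f_{ln}=p_0$. We claim that on this atom
\begin{equation}\label{eq:deep}
\sum_{j\geq0}\mathsf m\big(\tau>l+j,\ \tau\circ\sigma^{ln}>j\ \big|\ \cF_l\big)\leq C\log(1/\delta).
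\end{equation}
Let $p'=pf_1\cdots f_{ln}$, and let $N$ be a normalization of $M_l$. By \eqref{eq:hh}, $h(N(g))\leq3\delta^2$ for all futures $g$. Let $MQ$ be a normalization of $M$, and let the unit vector $\xi$ realize $\uh(MQ)$. Define, over $p'$,
\[
v(g)=H^k_{pg,p'g}\,M(g)Q\xi.
\]
Then $|v|$ is bounded above and below, $[v]\leq2C_0$ by Lemma \ref{frames}(d), and $h(v(g))\geq\delta/\Gamma$ by \eqref{eq:var}. At every future,
\[
\dist(v,\im N)/|v|\geq h(v)-h(N)\geq\delta/(2\Gamma).
\]
Thus $s((N,v))\geq\delta/C$, and $(N,v)$ satisfies the hypotheses of Lemma \ref{pair} with $\delta^2$ in place of $\delta$. Let $T$ be the stopping time of that lemma.

Suppose that $\tau(f)>l+j$ and $\tau(g)>j$, where $g=\sigma^{ln}f$. For $t\leq j$, the first inequality gives $\uh(N_t)<b$ along $g$. By \eqref{eq:hh}, the second gives $h(B_k^{tn}(pg)M(g))\leq3b$. By Lemma \ref{reduction}(ii) and \eqref{eq:var},
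\[
\uh(v_t)\leq h\big(B_k^{tn}(p'g)v(g)\big)\leq3\Gamma b<b_1.
\]
Hence $T(g)>j$. By \eqref{eq:K} and \eqref{eq:K2}, the conditional law of $g$ is at most $K^2\PP_{p'}$. So the sum in \eqref{eq:deep} is at most $K^2\E_{p'}T$, and the claim follows from Lemma \ref{pair}.

\smallskip\noindent\underline{Step 3: second moment.}
Fix an integer $J$, and set
\[
\Theta=\sum_{j=0}^J\mathsf m(\tau>j),\qquad
Y(x)=\sum_{i=0}^J\1\big\{x_{in}=p_0,\ \tau(\sigma^{in}x^+)>J-i\big\}.
\]
Thus $Y$ counts the copies of $M$ that have not exited by time $J$. By invariance of $\mu_k$,
\[
\int Y\,d\mu_k=\mu_k(x_0=p_0)\,\Theta\geq\Theta/C.
\]
Expand $Y^2$ over pairs $i\leq i'$, and put $l=i'-i$, $j=J-i'$. We obtain
\[
\int Y^2\,d\mu_k\leq2\sum_{l=0}^J\sum_{j=0}^J\mathsf m\big(\tau>l+j,\ f_{ln}=p_0,\ \tau\circ\sigma^{ln}>j\big).
\]
Condition the inner sum on $\cF_l$. If $l$ is shallow, it is at most $K\Theta$ by \eqref{eq:K2}, and Step 1 bounds the expected number of such $l$. If $l$ is deep, it is bounded by \eqref{eq:deep}, and the expected number of such $l\leq J$ is at most $\Theta$. Therefore
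\[
(\Theta/C)^2\leq\int Y^2\,d\mu_k\leq C\,\Theta\log(1/\delta).
\]
As $\Theta$ is finite, $\Theta\leq C\log(1/\delta)$. Let $J\to\infty$ and use \eqref{eq:K}.
\end{proof}

We can now close the induction.

\begin{proof}[Proof of Proposition \ref{nonacc}]
Choose $a<b/\Gamma$ small enough for Lemmas \ref{depth} and \ref{exit} to apply at that scale, and such that
\[
(\Gamma a/b)^\gamma\,C_1\log(\Gamma/a)\leq\eta.
\]
Let $\delta\leq a$, and let $t_0$ be given by smoothing with $j=2$. Let $t_*$ be the first time $t\geq t_0$ with $\uh(M_t)\geq b$. By smoothing and Lemma \ref{exit}, $\E_pt_*\leq C\log(1/\delta)$.

Suppose that $t\geq t_0$ and $\uh(M_t)\geq b$. Let $X_t$ be the number of steps spent below $a$ between time $t$ and the next time the guaranteed height is at least $b$. We have $\uh(M_{t+1})\geq b/\Gamma$. By Lemma \ref{depth} and \eqref{eq:ruin}, the conditional probability of $X_t>0$ is at most $(\Gamma a/b)^\gamma$. When the frame first passes below $a$, it is $(a/\Gamma)$-tame. Lemma \ref{exit} now gives $\E_p[X_t\mid\cF_t]\leq\eta$. Finally,
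\[
\sum_{t<T}\1\{\uh(M_t)<a\}\leq t_*+\sum_{t\geq t_0}\1\{t<T,\ \uh(M_t)\geq b\}\,X_t.
\]
Taking expectations proves the proposition.
\end{proof}

\subsection{Application to continuity}

\begin{proof}[Proof of Theorem \ref{thA}]
The top exponent is the infimum over $j$ of $j^{-1}\int\log\norm{B_k^j}\,d\mu_k$, so $\limsup_k\lambda_1(B_k,\mu_k)\leq\lambda$.

For the lower bound, fix $\eta>0$ and take $a$ from Proposition \ref{nonacc} with $r=1$. By \eqref{eq:fast} and \eqref{eq:K}, there is $J$ such that for large $k$, all $p$ and all vectors $v$ with $h(v)\geq a$,
\[
\PP_p\big(|B_k^{Jn}v|\geq e^{Jn(\lambda-2\eta)}|v|\big)\geq1-\eta.
\]
In every case $|B_k^{Jn}v|\geq e^{-JnC_2}|v|$, where $C_2=\log(C_0\Lambda)$. Note also that $\lambda\leq0$.

Over each past $p$, take the constant frame given by a unit vector $v$ orthogonal to $E(p)$. It has height $1$ and roughness $0$. Put $v_t=B_k^{tn}v$. By the Markov property,
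\[
\frac1{Jn}\,\E_p\log\frac{|v_{t+J}|}{|v_t|}\geq\lambda-2\eta-C_2\big(\eta+\PP_p(h(v_t)<a)\big).
\]
Average over $t<T$, where $T$ is a constant. The left side telescopes to $(Tn)^{-1}\E_p\log|v_T|+O(1/T)$. By Proposition \ref{nonacc}, the right side is at least $\lambda-2\eta(1+C_2)-O(1/T)$. Both errors are uniform in $p$. Bound $|v_T|$ by $\norm{B_k^{Tn}}$, integrate over $p$ and let $T\to\infty$. We get $\lambda_1(B_k,\mu_k)\geq\lambda-2\eta(1+C_2)$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
The top exponent of $\wedge^jA$ is $\lambda_1+\dots+\lambda_j$. Comparing singular values gives $\Lambda(\wedge^jA)\leq\Lambda(A)^{\min(j,d-j)}$. In case (i), Theorem \ref{thA} therefore applies to every exterior power. In case (ii), the Lipschitz constants are bounded for every $\theta$, and we choose $\theta$ so small that (i) holds.
\end{proof}

\section{Discontinuity in dimension three}\label{S5}

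This section proves Theorem \ref{thC}, and its notation is independent of the previous ones. Let $\norm\cdot_\theta$ be the sum of the supremum norm and the Lipschitz constant. We shall use that
\begin{equation}\label{eq:lip}
\norm\varphi_\theta\leq3\theta^{-u}\norm\varphi_\infty\qquad\text{if $\varphi(x)$ depends only on $(x_i)_{|i|\leq u}$.}
\end{equation}

Since $L^{-1}<\theta^{1/2}$, we can choose $\beta\in(\max(\theta,L^{-1}),1)$ close to $1$, then $q\in(0,1/400)$ small, and then $\rho$, so that
\[
\rho_0:=\beta^{-40}L^{20q-1}\ <\ \rho\ <\ \kappa:=(\theta\beta)^{1/2}\ <\ \beta.
\]
Let $\mu$ be the Bernoulli measure with $\mu(x_0=1)=q$. On $\R^3=\R^2\oplus\R$ define
\[
A(x)=D(x_0)\oplus\beta,\qquad D(0)=\diag(1,L^{-1}),\quad D(1)=\diag(\beta,1).
\]
Then $\norm{A(x)}\norm{A(x)^{-1}}\leq L$ and $\lambda_1(A,\mu)=q\log\beta$.

\begin{proposition}\label{drop}
There are locally constant cocycles $A_\ell$ with $\norm{A_\ell-A}_\theta\to0$ and $\limsup_\ell\lambda_1(A_\ell,\mu)\leq\frac1{200}\log\beta$.
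\end{proposition}

This proves Theorem \ref{thC} for $d=3$. For larger $d$, append diagonal entries equal to $\beta$.

\subsection{An approximate swap in the plane}

Let $\ell$ be large, $j=\lceil\sqrt\ell\,\rceil$ and $\eta=\exp(-\ell^{3/2})$. Let $R$ be the rotation by the small angle $\varepsilon>0$ defined by $\sin^2\varepsilon=(\eta+\beta^\ell)/(1+\beta^\ell)$. Set
\[
G(x)=R^{\chi_+(x)}D(x_0)R^{\chi_-(x)}.
\]
Here $\chi_-(x)=1$ if index $0$ begins a maximal run of at least $j$ ones, $\chi_+(x)=1$ if it ends such a run, and both vanish otherwise. Then $\norm{G(x)}=1$, and $G$ depends on the coordinates in $[-j,j]$. By \eqref{eq:lip},
\[
\norm{G\oplus\beta-A}_\theta=O(\beta^{\ell/2}\theta^{-j})\longrightarrow0.
\]
If $\lambda_1(G,\mu)<\log\beta$, we simply take $A_\ell=G\oplus\beta$. So assume from now on that $\lambda_1(G,\mu)\geq\log\beta$.

Consider the cylinder
\[
\cW=\{x_{-1}=0,\ x_0=\dots=x_{\ell-1}=1,\ x_\ell=0\},
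\]
and put $m=\lfloor1/(100\mu(\cW))\rfloor$, which grows exponentially with $\ell$. On $\cW$, the product $G^\ell$ equals $W=R\diag(\beta^\ell,1)R$. Our choice of $\varepsilon$ gives
\[
W_{11}=\beta^\ell\cos^2\varepsilon-\sin^2\varepsilon=-\eta.
\]
The products before and after the word are
\[
P_i(x)=G^i(\sigma^{-i}x),\qquad Q_i(x)=G^i(\sigma^\ell x).
\]
Let $z_i$ be the slope of a top left singular vector of $P_i$, and $z'_i$ that of a top right singular vector of $Q_i$. We break ties by a fixed rule and assign slope $0$ to a vertical vector.

Let $\cW'$ be the set of $x\in\cW$ satisfying the following conditions.
\begin{enumerate}[label=(\alph*)]
\item For all $i\geq1$, $\norm{P_i}$ and $\norm{Q_i}$ are at least $\beta^{20i}$.
\item For all $i\geq1$, each of the intervals $[-i,0)$ and $[\ell,\ell+i)$ carries at most $20qi$ ones.
\item No rotation occurs at the times in $[-\ell^2,0)\cup[\ell,\ell+\ell^2)$.
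\item $\sigma^tx\notin\cW$ for $0<|t|\leq3m$.
\end{enumerate}

\begin{lemma}\label{good}
For large $\ell$ we have $\mu(\cW')\geq\mu(\cW)/2$. On $\cW'$, the second singular values of $P_m$ and $Q_m$ are at most $\beta^m$, and
\[
z_{\ell^2}=z'_{\ell^2}=0,\qquad|z_i-z_{i-1}|,\ |z'_i-z'_{i-1}|\leq\rho^i\quad(i>\ell^2).
\]
\end{lemma}

\begin{proof}
We use the maximal inequality for superadditive processes, see \cite{AK}. If $T$ preserves $\mu$ and the integrable functions $\varphi_i\geq0$ satisfy $\varphi_{i+i'}\geq\varphi_i+\varphi_{i'}\circ T^i$, then
\[
\mu\{\sup\nolimits_i\varphi_i/i>u\}\leq u^{-1}\lim_i\frac1i\int\varphi_i\,d\mu.
\]
Indeed, the visits before time $N$ to $\{\max_{i\leq i_0}\varphi_i/i>u\}$ can be covered greedily by disjoint intervals on which $\varphi$ exceeds $u$ times the length. So they number at most $\varphi_{N+i_0}/u$.

Apply the inequality to $-\log\norm{P_i}$, whose mean growth rate is at most $\log(1/\beta)$, and to the number of ones in $[-i,0)$. The parts of (a), (b), (c) concerning negative times fail with probability at most $\frac1{10}+2\ell^2q^j$. When $x_{-1}=0$, they depend only on the negative coordinates. Conditioning on $\cW$ therefore multiplies this bound by at most $(1-q)^{-1}$. The same applies to the times $\geq\ell$. Two occurrences of the word overlap in at most one zero, so (d) fails with conditional probability at most $6m\mu(\cW)/(1-q)$. The total is less than $1/2$.

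On $\cW'$ we have $|\det P_i|\leq L^{(20q-1)i}$. The second singular value thus satisfies $s_2(P_i)\leq\beta^{20i}\rho_0^i\leq\beta^i$. Now $P_{i+1}$ is $P_i$ times a matrix of norm $1$. So the sine of the angle between their top left singular vectors is at most
\[
s_2(P_i)/\norm{P_{i+1}}\leq\beta^{-20}\rho_0^i.
\]
By (b) and (c), $P_{\ell^2}$ is diagonal and its first entry is the larger, so $z_{\ell^2}=0$. All later singular vectors are then nearly horizontal, and the bound on the slopes follows from $\rho_0<\rho$. For $Q_i$, apply the same argument to the transposes.
\end{proof}

\subsection{Factoring the correction}

An exact swap would mean $(1,z_m')\,W\,(1,z_m)^{\mathsf T}=0$. The third coordinate will let us add to $W_{11}$ a product of two numbers, one inserted before the word and one after it. We find these numbers by a Wiener--Hopf factorization.

Let $\cA$ be the space of formal series $\varphi=\sum_{a,b\geq0}\varphi_{a,b}X^aY^b$, where $\varphi_{a,b}$ is a real function of the coordinates of $x$ in $[-a-\ell,\,b+2\ell]$, and
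\[
\norm\varphi_\cA=\sum_{a,b}\kappa^{-a-b}\norm{\varphi_{a,b}}_\infty<\infty.
\]
This is a commutative unital Banach algebra. Evaluation $\varphi\mapsto\varphi(x)=\sum\varphi_{a,b}(x)$ is a homomorphism. The series supported on $\{a\geq b\}$ form a closed unital subalgebra $\cA^-$, and those supported on $\{a\leq b\}$ form another, $\cA^+$.

\begin{lemma}\label{factor}
For large $\ell$ there are $y\in\cA^-$ and $y'\in\cA^+$, of norm at most $2(\beta^{-\ell}\eta)^{1/2}$, such that for all $x\in\cW'$,
\[
(1,z'_m)\,W\,(1,z_m)^{\mathsf T}+\beta^\ell y(x)y'(x)=0.
\]
\end{lemma}

\begin{proof}
Define
\[
\mathsf z=\sum_{\ell^2<i\leq m}(z_i-z_{i-1})\,\1\{|z_i-z_{i-1}|\leq\rho^i\}\,X^i,
\]
and define $\mathsf z'$ likewise with $z'_i$ and $Y^i$. Both lie in $\cA$ and have norm $O((\rho/\kappa)^{\ell^2})$. By Lemma \ref{good}, they evaluate to $z_m$ and $z'_m$ on $\cW'$. The element
\[
\xi=\eta^{-1}(W_{12}\mathsf z+W_{21}\mathsf z'+W_{22}\mathsf z\mathsf z')
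\]
has norm tending to $0$ as $\ell\to\infty$. On $\cW'$ we have $(1,z'_m)W(1,z_m)^{\mathsf T}=-\eta(1-\xi(x))$.

Split $\log(1-\xi)=\varphi^-+\varphi^+$ according to whether $a\geq b$ or $a<b$. Both parts have small norm. Set
\[
y=(\beta^{-\ell}\eta)^{1/2}\exp\varphi^-,\qquad y'=(\beta^{-\ell}\eta)^{1/2}\exp\varphi^+.
\]
Then $\beta^\ell yy'=\eta(1-\xi)$, as required.
\end{proof}

\subsection{Carrying the correction in the third coordinate}

\begin{proof}[Proof of Proposition \ref{drop}]
For $a,b\geq0$ with $a+b\leq m$, put $n=n(a,b)=1+\lfloor|a-b|/2\rfloor$. Let $e=(1,0)^{\mathsf T}$. Define a row vector and a column vector by
\[
\mathsf r_{a,b}=\1_\cW\,\beta^{1-n}\,y_{a,b}\;e^{\mathsf T}P_n,\qquad
\mathsf c_{a,b}=\1_\cW\,\beta^{1-n}\,y'_{a,b}\;Q_ne.
\]
We insert them at the times $-n$ and $\ell+n-1$ relative to the word:
\[
A_\ell(x)=\begin{pmatrix}G(x)&\sum_{a+b\leq m}\mathsf c_{a,b}(\sigma^{1-\ell-n}x)\\[2pt]\sum_{a+b\leq m}\mathsf r_{a,b}(\sigma^{n}x)&\beta\end{pmatrix}.
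\]

\noindent\underline{The perturbation is small.}
The row $\mathsf r_{a,b}$ vanishes unless $a\geq b$, and the column $\mathsf c_{a,b}$ vanishes unless $a\leq b$. Each depends only on the coordinates in $[-a-\ell,b+2\ell]$. This interval lies within distance $\frac{a+b}2+2\ell+1$ of the time of insertion. Moreover $\beta^{1-n}\leq\beta^{-(a+b)/2}$ and $\norm{P_n},\norm{Q_n}\leq1$. By \eqref{eq:lip} and the definition of $\kappa$,
\[
\norm{A_\ell-G\oplus\beta}_\theta\leq3\theta^{-2\ell-1}\big(\norm y_\cA+\norm{y'}_\cA\big)\leq12\,\theta^{-2\ell-1}(\beta^{-\ell}\eta)^{1/2}\longrightarrow0.
\]
Hence $A_\ell\to A$. In particular $A_\ell$ is invertible and $\sup\norm{A_\ell}\leq1+o(1)$.

\smallskip\noindent\underline{The norm collapses around $\cW'$.}
Let $x\in\cW'$. By (d), the only insertions acting during $[-m,\ell+m)$ are those attached to the occurrence of the word at $0$. So $A_\ell$ is block lower triangular on $[-m,0)$, block diagonal on $[0,\ell)$, and block upper triangular on $[\ell,\ell+m)$.

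Let $\bar y,\bar y'$ be the sums of $y_{a,b}(x),y'_{a,b}(x)$ over $a+b\leq m$. They differ from $y(x),y'(x)$ by at most $\kappa^m$. A row inserted at time $-n$ is multiplied by $\beta^{n-1}$ on the way to time $0$, and so contributes $y_{a,b}e^{\mathsf T}P_m$. In the same way, a column contributes $y'_{a,b}Q_me$. Therefore
\[
A_\ell^{2m+\ell}(\sigma^{-m}x)=(Q_m\oplus\beta^m)\;N\;(P_m\oplus\beta^m),
\]
where
\[
N=\begin{pmatrix}I&\bar y'e\\0&1\end{pmatrix}\begin{pmatrix}W&0\\0&\beta^\ell\end{pmatrix}\begin{pmatrix}I&0\\\bar y\,e^{\mathsf T}&1\end{pmatrix}.
\]
The matrix $N$ is bounded, and its upper left block is $N_0=W+\beta^\ell\bar y\bar y'\,ee^{\mathsf T}$. Lemma \ref{factor} gives
\[
(1,z_m')\,N_0\,(1,z_m)^{\mathsf T}=O(\kappa^m).
\]
By Lemma \ref{good}, up to errors of norm $\beta^m$, the matrix $P_m$ is $(1,z_m)^{\mathsf T}$ times a bounded row, and $Q_m$ is a bounded column times $(1,z'_m)$. Since $\kappa<\beta$, we obtain
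\[
\norm{A_\ell^{2m+\ell}(\sigma^{-m}x)}\leq C\beta^m\qquad(x\in\cW'),
\]
with an absolute constant $C$.

\smallskip\noindent\underline{The exponent drops.}
By (d), the windows $[t-m,t+\ell+m)$ around the visits $t$ of an orbit to $\cW'$ are disjoint. Use the last estimate on each window, and the bound $1+o(1)$ at every other step. The ergodic theorem and Lemma \ref{good} yield
\[
\lambda_1(A_\ell,\mu)\leq\mu(\cW')\,(\log C+m\log\beta)+o(1)\leq\tfrac1{200}\log\beta+o(1).\qedhere
\]
\end{proof}

\section{Conclusion}\label{S6}

Three questions are left open by our arguments.

\begin{description}
\item[Intermediate exponents.] For $d\geq4$, Theorem \ref{thB} asks for more than $\theta\Lambda(A)^2<1$, because exterior powers increase the distortion. We do not know whether the extra bunching is necessary.
\item[The critical case.] Neither Theorem \ref{thA} nor Theorem \ref{thC} covers $\theta\Lambda(A)^2=1$.
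\item[Modulus of continuity.] Section \ref{S4} gives explicit bounds in $\delta$, but Proposition \ref{equator} is proved by compactness. A rate in \eqref{eq:fast} would be the first step toward a modulus of continuity at reducible cocycles.
\end{description}

\end{document}
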